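\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\Ltw}{\Lambda_{\mathrm{tw}}}
\renewcommand{\Re}{\operatorname{Re}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Closed geodesics and Kac--Ward square roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a closed oriented surface of genus $g$ and of variable negative curvature, the Ruelle zeta function twisted by a spin structure $q$ is the square of a meromorphic function, whose value at $0$ is $(-1)^{\Arf q}2^{g-1}$. It follows that in each mod $2$ homology class, the regularized number of finite sets of primitive closed geodesics, counted with the parity of their crossings, is $1/2$. The square root exists in any dimension for reversible Anosov flows with suitable coefficients. Its sign forces real resonances, and yields fast dynamos with a nonorientable unstable bundle, with no genericity assumption.
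\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Our aim is to carry the Kac--Ward identity over from graphs to geodesic flows in variable negative curvature.

Three lines of earlier work meet here.
\begin{enumerate}
\item Kac and Ward \cite{KW} and Sherman \cite{Sh} found that the zeta function of a planar graph becomes a perfect square once each closed path is given the sign of its rotation number. The square root is a product over unoriented paths, and it counts even subgraphs. On a surface of higher genus, there is one such square for each spin structure \cite{Lo,Ci}.
\item On a hyperbolic surface, the Selberg zeta function twisted by a spin structure is essentially the determinant of the square of the Dirac operator \cite{DP,Sa,BoS}. Its zeros have even order, and its order at $1/2$ detects the parity of the spin structure.
\item In variable curvature, Ruelle zeta functions are meromorphic by results of Giulietti--Liverani--Pollicott \cite{GLP} and Dyatlov--Zworski \cite{DZ1}. Their value at $0$ is stable under deformation by results of Dang--Guillarmou--Rivi\`ere--Shen \cite{DGRS} and Bismut--Shen \cite{BS}.
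\end{enumerate}

In variable curvature, the zeros are no longer given by a Dirac operator. The general theory only continues the product over oriented geodesics, and its square root is usually multivalued. Without any twist, for example, it branches at the topological entropy. This leaves two questions. Does the Kac--Ward product over unoriented geodesics have a meromorphic continuation? If it does, what is its sign at $0$? We have not seen these questions recorded in print. We answer both for every negatively curved metric on a closed oriented surface.

\subsection{The main results}
Let $\Sigma$ be a closed connected oriented surface of genus $g\ge 2$, with a smooth metric of negative curvature. Let $\mathcal G$ be the set of primitive unoriented closed geodesics. If $\Gamma\subset\mathcal G$ is finite, possibly empty, let $\ell_\Gamma$ be its total length, and let $[\Gamma]\in H_1(\Sigma,\Z_2)$ be its homology class. Let $\cro(\Gamma)$ be its number of crossings. This includes self-crossings, and a point on $j$ branches counts $\binom j2$ times. For $c\in H_1(\Sigma,\Z_2)$ and $\Re s\gg1$, set
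\begin{equation}\label{eq:K}
K_c(s)=\sum_{[\Gamma]=c}(-1)^{\cro(\Gamma)}e^{-s\ell_\Gamma}.
\end{equation}

\begin{theorem}\label{thm:half}
The function $K_c$ extends meromorphically to $\C$. It is holomorphic for $\Re s>0$ and at $0$. For every negatively curved metric and every $c$,
\begin{equation}
K_c(0)=\frac12.
\end{equation}
\end{theorem}

We identify spin structures with the quadratic forms $q$ on $H_1(\Sigma,\Z_2)$ that refine the intersection form. Let $E$ be a real orthogonal flat bundle of rank $r$ on $\Sigma$, with holonomy $h^E_\gamma$ along $\gamma$. For $\Re s\gg 1$, put
\begin{equation}\label{eq:Pq}
P_{q,E}(s)=\prod_{\gamma\in\mathcal G}\det\left(1+(-1)^{q([\gamma])+\cro(\gamma)}e^{-s\ell_\gamma}h^E_\gamma\right).
\end{equation}
Using Poincar\'e duality, we view the Stiefel--Whitney classes $w_1(E),w_2(E)$ as elements of $H_1(\Sigma,\Z_2)$ and $\Z_2$. Set
\begin{equation}\label{eq:nu}
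\nu(q,E)=r\Arf q+q(w_1(E))+w_2(E)\in\Z_2.
\end{equation}

\begin{theorem}\label{thm:pf}
The function $P_{q,E}$ extends meromorphically to $\C$. It is holomorphic for $\Re s>0$ and at $0$, and
\begin{equation}\label{eq:val}
P_{q,E}(0)=(-1)^{\nu(q,E)}2^{r(g-1)}.
\end{equation}
If $\nu(q,E)=1$, then $P_{q,E}$ vanishes at some real $s>0$.
\end{theorem}

The meromorphic continuation is a special case of Theorem \ref{thm:root}, which holds for reversible Anosov flows in any dimension.

The last assertion bears on a question of Benaroya, Enciso and Peralta-Salas \cite[Section 2.1]{BEP}. To a volume preserving Anosov flow in dimension $3$, they attach a growth rate $\Ltw\ge0$, obtained by counting closed orbits with their orientation signs. If $\Ltw>0$, the flow is a kinematic fast dynamo. They raise the question of whether $\Ltw$ is always positive. They prove that it is when the unstable bundle is orientable, and for generic flows. They also prove that contact and algebraic Anosov flows are fast dynamos.

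We will say that two volume preserving Anosov vector fields are \emph{connected} if they are joined by a smooth path of such fields. The invariant smooth volume form may vary along the path. In particular, a field is connected to all its smooth time changes.

\begin{theorem}\label{thm:dyn}
Let $N$ be a closed connected nonorientable hyperbolic surface of even Euler characteristic, and let $Y$ be its unit tangent bundle. There are double covers $\widehat Y\to Y$ that are nontrivial on the circle fibers, and half of them have the following property. If $Z$ is connected to the geodesic vector field on $Y$, then the lift of $Z$ to $\widehat Y$ has a nonorientable unstable bundle, satisfies $\Ltw>0$, and is a kinematic fast dynamo.
\end{theorem}

Theorem \ref{thm:dyn} answers the question of \cite{BEP} for these flows only. We do not settle it in general.

\subsection{How the results are proved}
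Time reversal and Poincar\'e duality together define a bilinear form on twisted differential forms, for which the flow is symmetric. A spin structure makes this form alternating in the middle degree. The residues of the resolvent then have even rank. This is the mechanism behind Kramers degeneracy in quantum mechanics, applied to an operator that is not self-adjoint.

Once the square root exists, its value at $0$ varies continuously with the metric, and the square of this value is constant. So the sign can be computed for a hyperbolic metric, where it is a mod $2$ index. The same sign is the sign of an ordinary twisted zeta function on a nonorientable surface. In that form it survives deformations that destroy reversibility, which gives Theorem \ref{thm:dyn}.

\subsection{Relation to earlier work}
The order at $0$ of the untwisted zeta function of a negatively curved surface was found by Dyatlov and Zworski \cite{DZ2}. Twisted values at $0$ were related to Reidemeister torsion by Fried \cite{Fr} in constant curvature, and in \cite{DGRS} in variable curvature. See also Humbert--Tao \cite{HT} for generic nonunitary twists. These results determine $P_{q,E}(0)^2$. The new points are the continuation of $P_{q,E}$ itself and its sign.

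Time reversal was used to exchange resonant and coresonant states in \cite{CDDP}. The pairing of closed orbits by an involution, and the Poincar\'e duality of resonant states, appear in \cite[Sections 3 and 6]{BS}. Theorem \ref{thm:half} is similar in spirit to the evaluation at $0$ of Poincar\'e series by Dang and Rivi\`ere \cite{DR}. The passage from Theorem \ref{thm:pf} to Theorem \ref{thm:half} is the sum over spin structures used for graphs in \cite{Ci}.

\subsection{Plan of the paper}
Section \ref{sec:res} states the results on resonances that we use. In Section \ref{sec:rev}, we construct the square root for reversible Anosov flows. In Section \ref{sec:spin}, we identify it with the Kac--Ward product. In Section \ref{sec:zero}, we compute its value at $0$, and we prove Theorems \ref{thm:half} and \ref{thm:pf}. Theorem \ref{thm:dyn} is proved in Section \ref{sec:dyn}.

\section{Resonances and zeta functions}\label{sec:res}
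Here we collect known results on twisted zeta functions. Subsection \ref{sub:det} concerns any dimension. Subsection \ref{sub:three} concerns volume preserving flows in dimension $3$.

\subsection{The dynamical determinants}\label{sub:det}
Let $Y$ be a closed connected oriented manifold of dimension $2p+1$. Let $Z$ be a smooth Anosov vector field with flow $\varphi_t$, whose stable and unstable bundles $T_sY,T_uY$ both have rank $p$. Let $F$ be a complex flat bundle on $Y$.

A form $u$ is \emph{horizontal} if $i_Zu=0$. For $0\le k\le 2p$, let $\Omega^k_Z(Y,F)$ be the space of smooth horizontal $k$-forms with values in $F$. Using parallel transport, $\varphi_t^*$ acts on this space. For $\Re s\gg1$, set
\begin{equation}\label{eq:G}
G_k(s)=\int_0^{\infty}e^{-st}\varphi_{-t}^*\,dt.
\end{equation}

Let $\mathcal O$ be the set of primitive closed orbits of $Z$. For $\gamma\in\mathcal O$, let $\ell_\gamma$ be its period, and let $h_\gamma$ be the holonomy of $F$ along $\gamma$. Let $A_\gamma$ be the restriction of $d\varphi_{-\ell_\gamma}$ to $T_uY\oplus T_sY$ at a point of $\gamma$, and let $o_\gamma$ be the sign of $\det A_\gamma|_{T_sY}$. For $\Re s\gg1$, put
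\begin{align}
D_k(s)&=\exp\Biggl(-\sum_{\gamma\in\mathcal O}\sum_{j\ge1}\frac{e^{-sj\ell_\gamma}}{j}\,\frac{\Tr[\Lambda^kA_\gamma^j]\Tr[h_\gamma^j]}{|\det(1-A_\gamma^j)|}\Biggr),\\
R_{Z,F}(s)&=\prod_{\gamma\in\mathcal O}\det\left(1-o_\gamma e^{-s\ell_\gamma}h_\gamma\right).\label{eq:R}
\end{align}

The next statement comes from \cite{FS,DZ1}. For general vector bundles, see \cite[Theorems 1, 2 and 4]{DG}.

\begin{theorem}\label{thm:DZ}
As an operator from $\Omega^k_Z(Y,F)$ to horizontal currents, $G_k(s)$ extends meromorphically to $\C$. Its residue $\Pi_k(s)$ at any $s\in\C$ has finite rank $m_k(s)$. The function $D_k$ extends to an entire function, and its order of vanishing at $s$ is $m_k(s)$.
\end{theorem}

We call $s$ a \emph{resonance} in degree $k$ if $m_k(s)>0$.

The sign of $\det(1-A_\gamma^j)=\sum_k(-1)^k\Tr[\Lambda^kA_\gamma^j]$ is $(-1)^po_\gamma^j$. Therefore, as in \cite{DZ1,BWS},
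\begin{equation}\label{eq:fact}
R_{Z,F}=\prod_{k=0}^{2p}D_k^{(-1)^{k+p}}.
\end{equation}

\subsection{Volume preserving flows in dimension three}\label{sub:three}
In this subsection, $p=1$, the bundle $F$ is unitary, and $H(Y,F)=0$.

\begin{theorem}\label{thm:def}
Let $Z_t$, $0\le t\le1$, be a smooth family of Anosov vector fields, each of which preserves a smooth volume form.
\begin{enumerate}
\item For every $t$, the point $0$ is not a resonance in any degree.
\item The nonzero number $R_{Z_t,F}(0)$ does not depend on $t$.
\item Fix $t_0$, and let $C\subset\C$ be a compact simple arc that ends at a large real number and contains no resonance of $Z_{t_0}$. For $t$ near $t_0$, the arc $C$ contains no resonance of $Z_t$, and $R_{Z_t,F}(s)$ is jointly continuous in $t$ and $s\in C$.
\end{enumerate}
\end{theorem}

These three facts are proved in \cite[Theorems 1 and 4, Sections 5 and 7]{DGRS}. Given (1), assertion (2) is also a special case of the flatness theorem \cite[Theorem 1.1]{BS}.

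\begin{proposition}\label{prop:hol}
If $Z$ preserves a smooth volume form $\mu$, then $R_{Z,F}$ is holomorphic for $\Re s>0$ and at $0$. Its order of vanishing at any such $s$ is $m_1(s)$.
\end{proposition}
\begin{proof}
Multiplication by $i_Z\mu$ identifies $\Omega^0_Z(Y,F)$ with $\Omega^2_Z(Y,F)$, and commutes with the flow. The flow acts unitarily on the $L^2$ sections of $F$. So for $k=0,2$, the integral \eqref{eq:G} converges in $L^2$ when $\Re s>0$, and $m_k(s)=0$ there. By Theorem \ref{thm:def}, $m_k(0)=0$ as well. By \eqref{eq:fact}, $R_{Z,F}=D_1/(D_0D_2)$, and the proposition follows.
\end{proof}

\section{Reversible flows and square roots}\label{sec:rev}
In this section, we show that $R_{Z,F}$ is a square when the flow is reversible and $F$ carries a suitable bilinear form. Subsection \ref{sub:kr} defines the square root for $\Re s\gg1$. Subsection \ref{sub:B} constructs a pairing of horizontal forms, and Subsection \ref{sub:root} uses it to continue the square root.

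The notation is that of Subsection \ref{sub:det}. We make no assumption of unitarity, acyclicity or volume preservation.

\subsection{Kramers forms}\label{sub:kr}
Let $\iota$ be a smooth involution of $Y$ without fixed points, such that $\iota_*Z=-Z$. Then
\begin{equation}\label{eq:rev}
\iota\varphi_t=\varphi_{-t}\iota.
\end{equation}
Let $\eta=\pm1$ be the degree of $\iota$.

\begin{definition}
A \emph{Kramers form} on $F$ is a flat family of nondegenerate bilinear maps $\beta_y:F_y\times F_{\iota y}\to\C$, $y\in Y$, such that
\begin{equation}\label{eq:kr}
\beta_{\iota y}(f',f)=(-1)^p\eta\,\beta_y(f,f').
\end{equation}
\end{definition}

Assume that $F$ has a Kramers form $\beta$. If $\gamma\in\mathcal O$, let $\bar\gamma\in\mathcal O$ be the curve $\iota\gamma$ run backwards.

\begin{proposition}\label{prop:pair}
The orbits $\gamma$ and $\bar\gamma$ are distinct, and they contribute the same factor to \eqref{eq:R}.
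\end{proposition}
\begin{proof}
If $\iota y=\varphi_ty$, then $\varphi_{t/2}y$ is fixed by $\iota$, by \eqref{eq:rev}. So $\gamma\ne\bar\gamma$. The two orbits have the same period. Since $\beta$ is flat, $h_{\bar\gamma}$ is the transpose of $h_\gamma$ with respect to $\beta$. Since $\iota$ exchanges $T_sY$ and $T_uY$, the number $o_{\bar\gamma}$ is the sign of $\det A_\gamma|_{T_uY}$. This sign is $o_\gamma$, because $Y$ is oriented.
\end{proof}

For $\Re s\gg1$, we may therefore set
\begin{equation}\label{eq:P}
P_{Z,F}(s)=\prod_{\{\gamma,\bar\gamma\}}\det\left(1-o_\gamma e^{-s\ell_\gamma}h_\gamma\right),
\end{equation}
with one factor for each pair. Then
\begin{equation}\label{eq:sq}
R_{Z,F}=P_{Z,F}^2.
\end{equation}

\subsection{A pairing of horizontal forms}\label{sub:B}
Let $\alpha$ be a smooth $1$-form such that $i_Z\alpha=1$. If $w$ is a scalar horizontal $2p$-form, put
\begin{equation}
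I(w)=\int_Y\alpha\wedge w.
\end{equation}
A horizontal form of degree $2p+1$ vanishes, so $I$ does not depend on $\alpha$. The forms $\varphi_{-t}^*\alpha$ and $-\iota^*\alpha$ are other admissible choices of $\alpha$. Hence
\begin{equation}\label{eq:I}
I(\varphi_t^*w)=I(w),\qquad I(\iota^*w)=-\eta I(w).
\end{equation}

For $u\in\Omega^k_Z(Y,F)$ and $v\in\Omega^{2p-k}_Z(Y,F)$, set
\begin{equation}
B(u,v)=I\left(\beta(u\wedge\iota^*v)\right).
\end{equation}
This extends to the case where one of $u,v$ is a horizontal current. The pointwise pairing is nondegenerate. So a horizontal current that is $B$-orthogonal to all smooth horizontal forms is zero.

\begin{proposition}\label{prop:B}
For $t\in\R$,
\begin{equation}\label{eq:B1}
B(\varphi_{-t}^*u,v)=B(u,\varphi_{-t}^*v).
\end{equation}
If $k=p$, then
\begin{equation}\label{eq:B2}
B(v,u)=-B(u,v).
\end{equation}
\end{proposition}
\begin{proof}
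By \eqref{eq:rev}, $\varphi_t^*\iota^*=\iota^*\varphi_{-t}^*$. Since $\beta$ is flat, we get
\[
\varphi_t^*\beta(\varphi_{-t}^*u\wedge\iota^*v)=\beta(u\wedge\iota^*\varphi_{-t}^*v).
\]
Together with the first identity in \eqref{eq:I}, this gives \eqref{eq:B1}.

Now let $k=p$. Exchanging two $p$-forms produces the sign $(-1)^p$. So by \eqref{eq:kr},
\[
\iota^*\beta(v\wedge\iota^*u)=(-1)^p(-1)^p\eta\,\beta(u\wedge\iota^*v)=\eta\,\beta(u\wedge\iota^*v).
\]
Applying $I$ and using the second identity in \eqref{eq:I}, we obtain $-\eta B(v,u)=\eta B(u,v)$, which is \eqref{eq:B2}.
\end{proof}

\subsection{The continuation of the square root}\label{sub:root}
\begin{theorem}\label{thm:root}
Assume that $F$ has a Kramers form. For every $s\in\C$, we have $m_k(s)=m_{2p-k}(s)$, and $m_p(s)$ is even. The function $P_{Z,F}$ extends meromorphically to $\C$.
\end{theorem}
\begin{proof}
By \eqref{eq:G} and \eqref{eq:B1}, for smooth $u,v$ and $\Re s\gg1$,
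\[
B(G_k(s)u,v)=B(u,G_{2p-k}(s)v).
\]
Both sides are meromorphic on $\C$. Taking residues, we get, for every $s$,
\begin{equation}\label{eq:Pi}
B(\Pi_k(s)u,v)=B(u,\Pi_{2p-k}(s)v).
\end{equation}
Since $B$ is nondegenerate, the left-hand side is a bilinear form of rank $m_k(s)$, and the right-hand side has rank $m_{2p-k}(s)$. So these two numbers are equal.

When $k=p$, equations \eqref{eq:B2} and \eqref{eq:Pi} show that the bilinear form $B(\Pi_p(s)u,v)$ is alternating. An alternating form of finite rank has even rank, so $m_p(s)$ is even.

By Theorem \ref{thm:DZ} and \eqref{eq:fact}, the order of $R_{Z,F}$ at $s$ is
\[
m_p(s)+2\sum_{k=0}^{p-1}(-1)^{k+p}m_k(s),
\]
which is even. A meromorphic function on $\C$ whose zeros and poles all have even order is the square of a meromorphic function. By \eqref{eq:sq}, one of the two square roots extends $P_{Z,F}$.
\end{proof}

\begin{corollary}
Let $X$ be a closed connected oriented negatively curved manifold of dimension at least $2$. Let $E$ be a complex flat bundle on $X$ with a flat symplectic form. Then the product $\prod_\gamma\det(1-e^{-s\ell_\gamma}h^E_\gamma)$ over the primitive unoriented closed geodesics extends meromorphically to $\C$.
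\end{corollary}
\begin{proof}
Let $Y$ be the unit tangent bundle, let $\iota v=-v$, and let $F$ be the pull-back of $E$. If $\alpha$ is the contact form, then $\iota^*\alpha=-\alpha$. As $\alpha\wedge(d\alpha)^p$ is a volume form, $\eta=(-1)^{p+1}$. So the symplectic form is a Kramers form. The stable bundle is isomorphic to $v^\perp$, which is orientable, and so $o_\gamma=1$.
\end{proof}

\begin{remark}
The sign in \eqref{eq:kr} matters. The trivial line bundle on this $Y$ has a form with the opposite symmetry. The corresponding function $R_{Z,F}$ has a simple zero at the topological entropy \cite{PP}, so it has no meromorphic square root.
\end{remark}

\section{Spin structures and crossings}\label{sec:spin}
We now return to the surface $\Sigma$. Subsection \ref{sub:john} expresses the holonomy of a spin structure through crossings. Subsection \ref{sub:kw} shows that \eqref{eq:Pq} is a special case of \eqref{eq:P}.

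\subsection{The holonomy of a spin structure}\label{sub:john}
Let $Y=(T\Sigma\setminus0)/\R_+^*$, and let $\pi:Y\to\Sigma$ be the projection. Any metric identifies $Y$ with its unit tangent bundle. A spin structure is a real flat line bundle $\mathcal S$ on $Y$, with holonomy $\pm1$, whose holonomy along the fibers of $\pi$ is $-1$.

If $\gamma$ is an immersed oriented closed curve in $\Sigma$, let $\epsilon(\gamma)=\pm1$ be the holonomy of $\mathcal S$ along its tangent lift. By Johnson \cite{Jo}, there is a unique function $q:H_1(\Sigma,\Z_2)\to\Z_2$ such that
\begin{equation}\label{eq:quad}
q(a+b)=q(a)+q(b)+a\cdot b,
\end{equation}
and such that, for simple closed curves,
\begin{equation}\label{eq:simple}
\epsilon(\gamma)=-(-1)^{q([\gamma])}.
\end{equation}
This is a bijection from spin structures to the $2^{2g}$ solutions of \eqref{eq:quad}. Tensoring $\mathcal S$ by the line bundle that is Poincar\'e dual to $c\in H_1(\Sigma,\Z_2)$ changes $q$ into $q_c(a)=q(a)+c\cdot a$. We will use the standard identities
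\begin{equation}\label{eq:arf}
\Arf q_c=\Arf q+q(c),\qquad \sum_q(-1)^{\Arf q}=2^g.
\end{equation}

The following form of Whitney's formula is well known.

\begin{proposition}\label{prop:wh}
If $\gamma\in\mathcal G$, then for either orientation of $\gamma$,
\begin{equation}\label{eq:wh}
\epsilon(\gamma)=-(-1)^{q([\gamma])+\cro(\gamma)}.
\end{equation}
\end{proposition}
\begin{proof}
Distinct branches of a primitive geodesic meet transversally. After a $C^1$ small perturbation, $\gamma$ has exactly $\cro(\gamma)$ double points and no other singularity.

Smooth each double point in the way that respects the orientation. Near such a point, the tangent directions can be kept in an open half-plane. So the homology class of the tangent lift does not change. We obtain disjoint simple curves $\gamma_1,\dots,\gamma_m$. Each smoothing changes the number of components by one, so $m\equiv\cro(\gamma)+1$ mod $2$. By \eqref{eq:quad} and \eqref{eq:simple},
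\[
\epsilon(\gamma)=\prod_{i=1}^m\epsilon(\gamma_i)=(-1)^{m+q([\gamma])},
\]
which is \eqref{eq:wh}.
\end{proof}

\subsection{The Kac--Ward product}\label{sub:kw}
Let $Z$ be the geodesic vector field, and let $\iota v=-v$. Here $p=1$, $\eta=1$ and $o_\gamma=1$. Put
\begin{equation}\label{eq:F}
F=\mathcal S\otimes\pi^*E\otimes\C.
\end{equation}

\begin{proposition}\label{prop:F}
The bundle $F$ is unitary, it has a Kramers form, and $H(Y,F)=0$. Moreover,
\begin{equation}\label{eq:same}
P_{Z,F}=P_{q,E}.
\end{equation}
\end{proposition}
\begin{proof}
The bundle $\mathcal S\otimes\pi^*E$ has a flat Euclidean metric, so $F$ is unitary. Let $\langle\ ,\ \rangle$ be the complex bilinear extension of this metric.

Let $T_y:F_y\to F_{\iota y}$ be parallel transport along the positive half-turn of the fiber. Then $T$ is flat, it preserves $\langle\ ,\ \rangle$, and $T_yT_{\iota y}=-1$. Set $\beta_y(f,f')=\langle T_yf,f'\rangle$. We get
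\[
\beta_{\iota y}(f',f)=\langle T_yT_{\iota y}f',T_yf\rangle=-\beta_y(f,f'),
\]
which is \eqref{eq:kr}.

The holonomy of $F$ along each fiber is $-1$, so $F$ has no cohomology along the fibers. By the Leray spectral sequence, $H(Y,F)=0$.

Finally, the pairs $\{\gamma,\bar\gamma\}$ correspond to the elements of $\mathcal G$, and $h_\gamma=\epsilon(\gamma)h_\gamma^E$. So \eqref{eq:same} follows from \eqref{eq:wh}.
\end{proof}

When $E$ is the trivial line bundle, we write $P_q$ for $P_{q,E}$.

\begin{proposition}\label{prop:exp}
For $\Re s\gg1$,
\begin{equation}\label{eq:inv}
K_c(s)=2^{-2g}\sum_q(-1)^{q(c)}P_q(s).
\end{equation}
\end{proposition}
\begin{proof}
The number of closed geodesics of length at most $T$ grows at most exponentially in $T$. So for $\Re s\gg1$, the product \eqref{eq:Pq} can be expanded into an absolutely convergent series.

Two distinct elements $\gamma,\gamma'\in\mathcal G$ cross $[\gamma]\cdot[\gamma']$ times mod $2$. By \eqref{eq:quad}, for every finite $\Gamma\subset\mathcal G$,
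\[
\sum_{\gamma\in\Gamma}\left(q([\gamma])+\cro(\gamma)\right)\equiv q([\Gamma])+\cro(\Gamma)\mod 2.
\]
Therefore $P_q=\sum_{c'}(-1)^{q(c')}K_{c'}$. The forms $q$ make up an affine space over the linear forms on $H_1(\Sigma,\Z_2)$. Hence $\sum_q(-1)^{q(c)+q(c')}$ is $2^{2g}$ if $c=c'$, and is $0$ otherwise. This gives \eqref{eq:inv}.
\end{proof}

\section{The value at zero}\label{sec:zero}
In Subsection \ref{sub:hyp}, we evaluate $P_{q,E}(0)$ for a hyperbolic metric. In Subsection \ref{sub:var}, we pass to variable curvature, and in Subsection \ref{sub:count}, we sum over spin structures.

By Theorem \ref{thm:root} and Propositions \ref{prop:hol} and \ref{prop:F}, we already know that $P_{q,E}$ is meromorphic on $\C$, and holomorphic for $\Re s>0$ and at $0$. For large real $s$, all the factors in \eqref{eq:Pq} are positive. In particular, $P_{q,E}$ is real on $[0,\infty)$, and it tends to $1$ at $+\infty$.

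\subsection{Constant curvature}\label{sub:hyp}
Assume that the curvature is $-1$, so that the area is $4\pi(g-1)$. The spin structure defines a square root $K^{1/2}$ of the canonical bundle. Let $\lambda_j\ge0$ be the eigenvalues of the square of the Dirac operator on $K^{1/2}\otimes E$. The multiplicity of the eigenvalue $0$ is
\[
d=\dim_\C H^0(\Sigma,K^{1/2}\otimes E).
\]
By results of Atiyah \cite{At}, Mumford \cite{Mu}, Johnson \cite{Jo} and Serre \cite{Se},
\begin{equation}\label{eq:mod2}
d\equiv\nu(q,E)\mod 2.
\end{equation}

Let
\[
S(s)=\prod_{k\ge0}R_{Z,F}(s+k)
\]
be the twisted Selberg zeta function. It is entire, and
\begin{equation}\label{eq:RS}
R_{Z,F}(s)=S(s)/S(s+1).
\end{equation}
If $\psi$ is the logarithmic derivative of the Gamma function, put
\[
H(z)=\frac{S'}{S}\left(\tfrac12+z\right),\qquad \Psi(z)=\psi(z)+\psi(z+1).
\]
We use the Selberg trace formula for spinors, in its resolvent form \cite{Fay,He}; see also \cite{Sa,BoS}. It is the following identity of meromorphic functions of $z$ and $w$:
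\begin{equation}\label{eq:tr}
\frac{H(z)}{2z}-\frac{H(w)}{2w}=\sum_j\left(\frac1{\lambda_j+z^2}-\frac1{\lambda_j+w^2}\right)+r(g-1)\left(\Psi(z)-\Psi(w)\right).
\end{equation}

\begin{proposition}\label{prop:hyp}
Equation \eqref{eq:val} holds for hyperbolic metrics.
\end{proposition}
\begin{proof}
The function $z\Psi(z)$ is holomorphic for $\Re z>-1$. By \eqref{eq:tr}, $H$ is regular on $(-1,\infty)\setminus\{0\}$, and its residue at $0$ is $2d$. So on $[0,\infty)$, the function $S$ has order $2d$ at $1/2$ and vanishes nowhere else. By \eqref{eq:RS}, the same is true of $R_{Z,F}$. Hence $P_{q,E}$ has order $d$ at $1/2$ and no other zero on $[0,\infty)$. The sign of $P_{q,E}(0)$ is therefore $(-1)^d$.

The reflection formula gives $\Psi(z)-\Psi(-z)=-2\pi\cot\pi z$. Taking $w=-z$ in \eqref{eq:tr}, we obtain
\[
\frac{d}{dz}\log\frac{S(\frac12+z)}{S(\frac12-z)}=H(z)+H(-z)=-4\pi r(g-1)\,z\cot\pi z.
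\]
Since $S$ has even order at $1/2$, the quotient on the left is equal to $1$ at $z=0$. Also,
\[
\int_0^{1/2}z\cot\pi z\,dz=\frac{\log2}{2\pi}.
\]
It follows that $R_{Z,F}(0)=S(0)/S(1)=2^{2r(g-1)}$. By \eqref{eq:sq} and \eqref{eq:mod2}, we get \eqref{eq:val}.
\end{proof}

\subsection{Variable curvature}\label{sub:var}
\begin{proof}[Proof of Theorem \ref{thm:pf}]
Write the metric as $e^{2f}g_0$, where $g_0$ is hyperbolic. Let $\Delta$ be the nonpositive Laplacian of $g_0$. The curvature of $g_t=e^{2tf}g_0$ is
\[
e^{-2tf}(-1-t\Delta f).
\]
The second factor is affine in $t$, and it is negative at $t=0$ and $t=1$. So $g_t$ is negatively curved for $0\le t\le1$.

The geodesic vector fields $Z_t$ form a smooth family of volume preserving Anosov vector fields on $Y$, all reversed by $\iota$. The bundle $F$ in \eqref{eq:F} does not depend on $t$. Put $R_t=R_{Z_t,F}$ and $P_t=P_{Z_t,F}$. By Theorem \ref{thm:def}, $P_t(0)^2$ is a nonzero constant. It is then enough to show that $P_t(0)$ is continuous in $t$.

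The topological entropies of the $Z_t$ are bounded. Choose a real number $s_1$ so large that all the products \eqref{eq:P} converge at $s_1$, and that $s_1$ is not a resonance of any $Z_t$. Then $P_t(s_1)$ is the positive square root of $R_t(s_1)$.

Fix $t_0$. The resonances of $Z_{t_0}$ are discrete, and $0$ is not one of them. So there is a simple arc $C$ from $0$ to $s_1$ that avoids them. By Theorem \ref{thm:def}, for $t$ near $t_0$ and $s\in C$, the function $R_t(s)$ is jointly continuous and nonzero. For each such $t$, the restriction of $P_t$ to $C$ is the continuous square root of $R_t$ that is positive at $s_1$. Thus $P_t(0)$ is continuous at $t_0$.

Equation \eqref{eq:val} now follows from Proposition \ref{prop:hyp}. If $\nu(q,E)=1$, the real continuous function $P_{q,E}$ on $[0,\infty)$ is negative at $0$ and tends to $1$, so it vanishes at some $s>0$.
\end{proof}

\begin{remark}
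The meromorphic continuation holds for every metric whose geodesic flow is Anosov. Our proof of \eqref{eq:val} needs a path of such metrics to a hyperbolic one. We do not determine the sign without such a path.
\end{remark}

\subsection{The regularized count}\label{sub:count}
\begin{proof}[Proof of Theorem \ref{thm:half}]
The analytic assertions follow from Theorem \ref{thm:pf} and \eqref{eq:inv}. By \eqref{eq:val} and \eqref{eq:arf},
\[
K_c(0)=2^{-2g}\,2^{g-1}\sum_q(-1)^{q(c)+\Arf q}=2^{-g-1}\sum_q(-1)^{\Arf q_c}.
\]
The map $q\mapsto q_c$ is a bijection, so the last sum is $2^g$. Hence $K_c(0)=1/2$.
\end{proof}

\section{Real resonances and fast dynamos}\label{sec:dyn}
In Subsection \ref{sub:crit}, we show that a negative value at $0$ of a twisted zeta function produces a fast dynamo. In Subsection \ref{sub:non}, we obtain such negative values from Theorem \ref{thm:pf}.

\subsection{A sign criterion}\label{sub:crit}
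A divergence free vector field $Z$ on a closed oriented Riemannian $3$-manifold is a \emph{kinematic fast dynamo} if the equation
\[
\partial_tb=-L_Zb+\varepsilon\Delta b,\qquad\operatorname{div}b=0,
\]
has solutions that grow exponentially, at a rate bounded below by a positive constant for all small $\varepsilon>0$. The next statement is contained in \cite[Theorem A, equation (3.5) and Lemma 4]{BEP}.

\begin{theorem}\label{thm:BEP}
Let $Z$ be a volume preserving Anosov vector field on a closed connected oriented $3$-manifold. Assume that $s$ is a resonance in degree $1$ for the trivial line bundle, and that $\Re s>0$. Then $\Ltw\ge\Re s$. Moreover, $Z$ is a kinematic fast dynamo for every metric for which it is divergence free.
\end{theorem}

Let $Y$ be a closed connected oriented $3$-manifold. Let $L$ be a real flat line bundle with holonomy $\pm1$, such that $H(Y,L)=0$. We also write $L$ for its complexification. Let $\widehat Y\to Y$ be the associated double cover, which is connected.

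\begin{proposition}\label{prop:crit}
Let $Z_0$ be a volume preserving Anosov vector field on $Y$ such that $R_{Z_0,L}(0)<0$. If $Z$ is connected to $Z_0$, then the lift of $Z$ to $\widehat Y$ has a real resonance $s>0$ in degree $1$, for the trivial line bundle.
\end{proposition}
\begin{proof}
By Theorem \ref{thm:def}, $R_{Z,L}(0)<0$. By Proposition \ref{prop:hol}, $R_{Z,L}$ is continuous on $[0,\infty)$. It is real there, and it tends to $1$ at $+\infty$. So it vanishes at some $s>0$. By Proposition \ref{prop:hol} again, $m_1(s)>0$ for the bundle $L$.

Forms on $Y$ with values in $L$ are the forms on $\widehat Y$ that are odd under the deck transformation. This identification intertwines the operators \eqref{eq:G}. Therefore the operator $G_1$ on $\widehat Y$ has a nonzero residue at $s$.
\end{proof}

\subsection{Nonorientable surfaces}\label{sub:non}
Let $N$ and $Y$ be as in Theorem \ref{thm:dyn}, and let $Z_0$ be the geodesic vector field. The contact form orients $Y$. The stable and unstable bundles are isomorphic to $v^\perp$. So their orientation character is the pull-back of the orientation character $w$ of $N$, and $o_\gamma=w(\gamma)$.

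Let $\mathcal L$ be the set of real flat line bundles on $Y$, with holonomy $\pm1$, whose holonomy along the fibers is $-1$. Since $\chi(N)$ is even, $w_2(TN)=0$. By the Gysin sequence, $\mathcal L$ is a nonempty affine space over $H^1(N,\Z_2)$. Its elements classify the double covers in Theorem \ref{thm:dyn}. As in Proposition \ref{prop:F}, $H(Y,L)=0$ for $L\in\mathcal L$.

Let $\Sigma\to N$ be the orientation cover. Its genus is $1-\chi(N)$. The pull-back of $L\in\mathcal L$ is a spin structure on $\Sigma$, whose quadratic form we denote by $q_L$. As before, $\epsilon(\gamma)$ is the holonomy of $L$ along the tangent lift of an immersed closed curve $\gamma$ in $N$.

\begin{proposition}\label{prop:non}
For $L\in\mathcal L$, we have $R_{Z_0,L}=P_{q_L}$. In particular,
\begin{equation}\label{eq:non}
R_{Z_0,L}(0)=(-1)^{\Arf q_L}\,2^{-\chi(N)}.
\end{equation}
Exactly half of the $L\in\mathcal L$ satisfy $\Arf q_L=1$.
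\end{proposition}
\begin{proof}
Let $\gamma$ be a primitive oriented closed geodesic in $N$. Rotate its tangent vector by $\pi$, in a direction chosen continuously along $\gamma$. If $w(\gamma)=1$, this is a homotopy from the tangent lift to its image under $v\mapsto-v$. If $w(\gamma)=-1$, the direction of rotation is reversed after one period, and the two lifts differ by a fiber in $H_1(Y,\Z_2)$. Thus
\[
\epsilon(\bar\gamma)=w(\gamma)\epsilon(\gamma).
\]
Put $x=e^{-s\ell_\gamma}$, and consider the two cases.

If $w(\gamma)=1$, the pair $\{\gamma,\bar\gamma\}$ contributes $(1-\epsilon(\gamma)x)^2$ to $R_{Z_0,L}(s)$. The preimage of $\gamma$ in $\Sigma$ consists of two geodesics, each of length $\ell_\gamma$ and holonomy $\epsilon(\gamma)$. Together they contribute the same factor to $P_{q_L}(s)$.

If $w(\gamma)=-1$, the pair contributes $(1-x)(1+x)$ to $R_{Z_0,L}(s)$. The preimage of $\gamma$ is a single geodesic, of length $2\ell_\gamma$ and holonomy $\epsilon(\gamma)^2=1$. It contributes $1-x^2$ to $P_{q_L}(s)$.

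So $R_{Z_0,L}=P_{q_L}$, and \eqref{eq:non} follows from \eqref{eq:val}.

Finally, let $a$ be a one-sided simple closed curve in $N$. Its preimage $\widetilde a$ in $\Sigma$ is a simple closed curve, with holonomy $\epsilon(a)^2=1$. By \eqref{eq:simple}, $q_L([\widetilde a])=1$. Tensoring $L$ by the line bundle that is Poincar\'e dual to $a$ changes $q_L$ into $(q_L)_{[\widetilde a]}$. By \eqref{eq:arf}, this involution of $\mathcal L$ changes the Arf invariant, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyn}]
Take $L\in\mathcal L$ with $\Arf q_L=1$, and let $\widehat Y$ be the associated double cover. By \eqref{eq:non}, $R_{Z_0,L}(0)<0$. Let $Z$ be connected to $Z_0$. By Proposition \ref{prop:crit} and Theorem \ref{thm:BEP}, the lift of $Z$ satisfies $\Ltw>0$, and it is a kinematic fast dynamo.

The unstable bundle varies continuously along a path of Anosov vector fields. So the orientation character of the unstable bundle of $Z$ is still $w$. This character is nontrivial on $Y$. It is trivial on the fibers, so it is not the holonomy character of $L$. Hence its pull-back to $\widehat Y$ is nontrivial, and the lifted unstable bundle is not orientable.
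\end{proof}

\begin{thebibliography}{DGRS}
\bibitem[At]{At} M.~F. Atiyah, \emph{Riemann surfaces and spin structures}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{4} (1971), 47--62.
\bibitem[BEP]{BEP} I.~Benaroya, A.~Enciso, and D.~Peralta-Salas, \emph{Generic Anosov flows are kinematic fast dynamos}, arXiv:2612.37561.
\bibitem[BS]{BS} J.-M. Bismut and S.~Shen, \emph{Anosov vector fields and Fried sections}, arXiv preprint, 2024.
\bibitem[BoS]{BoS} J.~Bolte and H.-M. Stiepan, \emph{The Selberg trace formula for Dirac operators}, J. Math. Phys. \textbf{47} (2006), 112104.
\bibitem[BWS]{BWS} Y.~Borns-Weil and S.~Shen, \emph{Dynamical zeta functions in the nonorientable case}, Nonlinearity \textbf{34} (2021), 7322--7334.
\bibitem[CDDP]{CDDP} M.~Ceki\'c, B.~Delarue, S.~Dyatlov, and G.~P. Paternain, \emph{The Ruelle zeta function at zero for nearly hyperbolic 3-manifolds}, Invent. Math. \textbf{229} (2022), 303--394.
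\bibitem[Ci]{Ci} D.~Cimasoni, \emph{A generalized Kac--Ward formula}, J. Stat. Mech. (2010), P07023.
\bibitem[DGRS]{DGRS} N.~V. Dang, C.~Guillarmou, G.~Rivi\`ere, and S.~Shen, \emph{The Fried conjecture in small dimensions}, Invent. Math. \textbf{220} (2020), 525--579.
\bibitem[DR]{DR} N.~V. Dang and G.~Rivi\`ere, \emph{Poincar\'e series and linking of Legendrian knots}, Duke Math. J. \textbf{173} (2024), 1--74.
\bibitem[DP]{DP} E.~D'Hoker and D.~H. Phong, \emph{On determinants of Laplacians on Riemann surfaces}, Comm. Math. Phys. \textbf{104} (1986), 537--545.
\bibitem[DG]{DG} S.~Dyatlov and C.~Guillarmou, \emph{Pollicott--Ruelle resonances for open systems}, Ann. Henri Poincar\'e \textbf{17} (2016), 3089--3146.
\bibitem[DZ1]{DZ1} S.~Dyatlov and M.~Zworski, \emph{Dynamical zeta functions for Anosov flows via microlocal analysis}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016), 543--577.
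\bibitem[DZ2]{DZ2} S.~Dyatlov and M.~Zworski, \emph{Ruelle zeta function at zero for surfaces}, Invent. Math. \textbf{210} (2017), 211--229.
\bibitem[FS]{FS} F.~Faure and J.~Sj\"ostrand, \emph{Upper bound on the density of Ruelle resonances for Anosov flows}, Comm. Math. Phys. \textbf{308} (2011), 325--364.
\bibitem[Fay]{Fay} J.~D. Fay, \emph{Fourier coefficients of the resolvent for a Fuchsian group}, J. Reine Angew. Math. \textbf{293/294} (1977), 143--203.
\bibitem[Fr]{Fr} D.~Fried, \emph{Fuchsian groups and Reidemeister torsion}, Contemp. Math. \textbf{53} (1986), 141--163.
\bibitem[GLP]{GLP} P.~Giulietti, C.~Liverani, and M.~Pollicott, \emph{Anosov flows and dynamical zeta functions}, Ann. of Math. (2) \textbf{178} (2013), 687--773.
\bibitem[He]{He} D.~A. Hejhal, \emph{The Selberg trace formula for $\mathrm{PSL}(2,\R)$}, Vols. 1 and 2, Lecture Notes in Math. 548 and 1001, Springer, 1976 and 1983.
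\bibitem[HT]{HT} T.~Humbert and Z.~Tao, \emph{Generic twisted Pollicott--Ruelle resonances and zeta function at zero}, arXiv:2602.12166.
\bibitem[Jo]{Jo} D.~Johnson, \emph{Spin structures and quadratic forms on surfaces}, J. London Math. Soc. (2) \textbf{22} (1980), 365--373.
\bibitem[KW]{KW} M.~Kac and J.~C. Ward, \emph{A combinatorial solution of the two-dimensional Ising model}, Phys. Rev. \textbf{88} (1952), 1332--1337.
\bibitem[Lo]{Lo} M.~Loebl, \emph{A discrete non-Pfaffian approach to the Ising problem}, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. \textbf{63} (2004), 145--154.
\bibitem[Mu]{Mu} D.~Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{4} (1971), 181--192.
\bibitem[PP]{PP} W.~Parry and M.~Pollicott, \emph{An analogue of the prime number theorem for closed orbits of Axiom A flows}, Ann. of Math. (2) \textbf{118} (1983), 573--591.
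\bibitem[Sa]{Sa} P.~Sarnak, \emph{Determinants of Laplacians}, Comm. Math. Phys. \textbf{110} (1987), 113--120.
\bibitem[Se]{Se} J.-P. Serre, \emph{Rev\^etements \`a ramification impaire et th\^eta-caract\'eristiques}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{311} (1990), 547--552.
\bibitem[Sh]{Sh} S.~Sherman, \emph{Combinatorial aspects of the Ising model for ferromagnetism. I. A conjecture of Feynman on paths and graphs}, J. Math. Phys. \textbf{1} (1960), 202--217.
\end{thebibliography}
\end{document}
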